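\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\mm{\mathcal{M}}
\def\mbar{\overline{\mathcal{M}}}
\def\dd{\mathcal{D}}
\def\ee{\mathcal{E}}
\def\oo{\mathcal{O}}
\def\qbar{\overline{\qq}}
\def\CH{\mathrm{CH}}
\def\End{\mathrm{End}}
\def\Sp{\mathrm{Sp}}
\def\tr{\mathrm{tr}}

\numberwithin{equation}{section}

\begin{document}

\title{Gross-Schoen heights and Ceresa's theorem for a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in large genus the curves whose Ceresa cycle is torsion modulo algebraic equivalence are not Zariski dense in the moduli space of curves. The main step is an inequality valid in every genus: for such a curve over a number field, the admissible self-intersection of the dualizing sheaf is at most four times the sum of Zhang's $\varphi$-invariants. It comes from computing the height of one component of the Gross-Schoen cycle in two ways. The remaining tools are Weil-Petersson volumes and the counting method of Pila and Zannier.
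\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $X$ be a smooth projective connected curve of genus $g\geq 2$ over an algebraically closed field of characteristic zero, embedded in its jacobian $J$ by a divisor $e$ of degree one. The Ceresa cycle $X-[-1]_*X$ is homologically trivial, and its class modulo algebraic equivalence does not depend on $e$. We call $X$ \emph{exceptional} if this class is torsion. Equivalently, a multiple of the Gross-Schoen cycle $\Delta_e$ on $X^3$ is algebraically trivial \cite{gs}, \cite{zh}. Hyperelliptic curves are exceptional, and so are some others \cite{bs}, \cite{ls}.

G. Ceresa \cite{ce} proved that a very general complex curve of genus $g\geq3$ is not exceptional. His theorem removes countably many subvarieties from the moduli space $\mm_g$. We show that in large genus finitely many suffice.

\begin{thm} \label{thmA}
There is an integer $g_0$ such that for all $g\geq g_0$ the exceptional curves are not Zariski dense in $\mm_g$. That is, there is a dense Zariski open subset $U$ of $\mm_g$ such that the Ceresa cycle of every curve in $U(\CC)$ has infinite order modulo algebraic equivalence.
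\end{thm}

The closest earlier results concern rational equivalence and the Abel-Jacobi invariant. Z. Gao and S. Zhang \cite{gz} prove a Northcott property for the height of the Gross-Schoen cycle on a dense open subset of $\mm_g$. They, R. Hain \cite{hrank}, and M. Kerr and S. Tayou \cite{kt} show that on such a subset the Ceresa normal function is torsion at only countably many points. For special families see \cite{bd}, \cite{ss}. The locus of exceptional curves is studied by J. Laga and A. Shnidman \cite{ls}.

These results leave Theorem \ref{thmA} open, even for points over a fixed number field. An algebraically trivial cycle may have large height. Its Abel-Jacobi invariant is only required to lie in the abelian part of the intermediate jacobian, and the curves for which that part jumps are dense in $\mm_g$ \cite{iz}. So we need a consequence of algebraic triviality that is uniform over all possible Hodge structures.

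Suppose that $X$ is defined over a number field $k$ and has semistable reduction. Let $(\omega,\omega)_a$ be the admissible self-intersection of its dualizing sheaf \cite{zhadm}, and put $\varphi(X)=\sum_v\varphi(X_v)\log Nv$, with the local invariants $\varphi(X_v)$ of \cite{zh}; our notation is that of \cite{dj}. Let $\xi$ be a divisor class such that $(2g-2)\xi$ is canonical. Zhang's formula \cite{zh}, Theorem 1.3.1 reads
\begin{equation} \label{zhang}
(\Delta_\xi,\Delta_\xi)=\frac{2g+1}{2g-2}\,(\omega,\omega)_a-\varphi(X)\,.
\end{equation}
If $\Delta_\xi$ is torsion in the Chow group, it expresses $(\omega,\omega)_a$ through local invariants. We find that algebraic triviality has nearly the same effect.

\begin{thm} \label{thmB}
Let $X$ be a semistable curve of genus $g\geq2$ over a number field $k$. If $X_{\bar k}$ is exceptional, then $(\omega,\omega)_a\leq 4\,\varphi(X)$.
\end{thm}

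To prove this we average the square of the complex structure of $J$ over a compact form of the motivic Galois group. The result is an algebraic correspondence $\Omega$. On an algebraically trivial cycle it multiplies the height by $1/3$. On the other hand $\Omega$ satisfies a Bianchi identity, which reduces the same height to known terms and local integrals. This reduction can be viewed as an arithmetic counterpart of Hain's quadratic relations in the Torelli Lie algebra \cite{hinf}.

A general curve of large genus satisfies the opposite inequality up to a bounded error. We thus obtain the following.

\begin{thm} \label{thmC}
For all sufficiently large $g$ there is a dense Zariski open subset $U$ of $\mm_g$ such that the exceptional curves in $U(\qbar)$ have bounded stable Faltings height.
\end{thm}

Here we use the recent theorem of B. Bakker and S. Grushevsky \cite{bg} that the slope of $\mbar_g$ tends to zero. It does not suffice by itself, because $\varphi$ is not bounded by a fixed multiple of the number of nodes. We complement it with a divisor that vanishes along deeper boundary strata, obtained by adapting M. Mirzakhani's estimate for the Cheeger constant of a random surface \cite{mi}.

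Theorem \ref{thmA} follows from Theorem \ref{thmC} by the method of J. Pila and U. Zannier \cite{pz}, using the Masser-W\"ustholz estimate for Hodge tensors of G. Baldi, G. Binyamini, C. Daw and D. Urbanik \cite{bbdu}. We have not computed $g_0$, and Theorem \ref{thmA} remains open for $3\leq g<g_0$. The conjectured non-negativity of $(\Delta_\xi,\Delta_\xi)$ is neither used nor proved.

Sections \ref{measures} and \ref{components} develop the height calculus that gives Theorem \ref{thmB} in Section \ref{proofB}. Section \ref{divisors} constructs the divisor just mentioned, and Section \ref{proofC} proves Theorem \ref{thmC}. Section \ref{torsion} bounds orders of torsion classes, and Section \ref{proofA} proves Theorem \ref{thmA}.

\section{Canonical measures on powers of a jacobian} \label{measures}

In Sections \ref{measures}--\ref{proofB} we fix a semistable curve $X$ over a number field $k$, which we enlarge whenever necessary. We embed $X$ in $J$ by $\xi$. Cycles have real coefficients. Line bundles have rational coefficients and are written additively.

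Let $\theta$ be the symmetric theta bundle with its canonical adelic metric, which is semipositive. For morphisms $a,b$ from a variety to $J$ put
\[ \theta(a)=a^*\theta\,,\qquad P(a,b)=\theta(a+b)-\theta(a)-\theta(b)\,. \]
The metrized line bundle $P(a,b)$ is symmetric and biadditive in $a,b$. The letters $a,b,x,y$ will denote coordinates on products, and $P$ is the Poincar\'e bundle on $J\times J$. We write $\cap$ for intersection in the Chow group and a dot for the real intersection numbers of integrable adelic line bundles. For a non-zero rational section $s$ of $L_0$ on a $d$-dimensional variety $Y$ one has \cite{ct}
\begin{equation} \label{induction}
Y\cdot L_0\cdots L_d=\mathrm{div}(s)\cdot L_1\cdots L_d-\sum_v\log Nv\int_{Y_v^{\mathrm{an}}}\log\|s\|\,c_1(L_1)\cdots c_1(L_d)\,.
\end{equation}

The next lemma allows us to forget certain metrics.

\begin{lem} \label{weight}
Let $Y,Y'$ be projective varieties, and consider a product
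\[ \Phi=P(a_1,x_1)\cdots P(a_r,x_r)\,N_1\cdots N_m \]
on $Y\times Y'$, with $a_i\colon Y\to J$, $x_i\colon Y'\to J$ and $N_i$ integrable on $Y'$. Assume that its \emph{weight} $r+2m$ differs from $2\dim Y'$. Then for a cycle $Z$ and integrable line bundles $L_1,\ldots,L_j$ on $Y$, the number $(Z\times Y')\cdot\Phi L_1\cdots L_j$ depends only on the class $Z\cap L_1\cdots L_j$ in $\CH_*(Y)$.
\end{lem}
\begin{proof}
By (\ref{induction}) it suffices to prove that the measure $c_1(\Phi)c_1(L_1)\cdots c_1(L_j)$ on $Z\times Y'$ vanishes at every place, whenever $Z$ is a subvariety for which it is defined. We may assume that the $L_i$ and $N_i$ are semipositive. For $t=p/q$ with $p,q$ positive integers, the bundles
\[ t\,\theta(a_i)+t^{-1}\theta(x_i)\pm P(a_i,x_i)=\theta(pa_i\pm qx_i)/pq \]
are semipositive. So the absolute value of our measure is at most the measure obtained on replacing each $P(a_i,x_i)$ by $t\,\theta(a_i)+t^{-1}\theta(x_i)$. The mass of the latter is a constant times $t^{r+2m-2\dim Y'}$. Now let $t$ tend to $0$ or to $\infty$.
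\end{proof}

In particular
\[ B(c,c')=-(c\times c')\cdot P^3 \]
is a well-defined symmetric bilinear form on $\CH_1(J)$. By \cite{zh}, Theorem 2.3.5 we have $B(X,X)=(\Delta_\xi,\Delta_\xi)$.

Fix a place $v$. A \emph{weighted curve} is a tuple $c=(Y,f,\Phi,b)$ of the following kind: $Y$ is a subvariety of dimension $d\geq1$ of a power $J^n$, $f$ is a real continuous function on $Y_v^{\mathrm{an}}$, $\Phi$ is a product of $d-1$ canonically metrized symmetric line bundles on $J^n$, and $b\colon J^n\to J$ is a homomorphism. Put
\[ \langle c,c'\rangle=-\int_{(Y\times Y')_v^{\mathrm{an}}}ff'\,c_1(\Phi)\,c_1(\Phi')\,c_1(P(b,b'))^2\,. \]

\begin{lem} \label{positive}
This pairing is positive semi-definite on real linear combinations of weighted curves.
\end{lem}
\begin{proof}
Let $v$ be archimedean, and choose flat coordinates on $J_v$ that are orthonormal for $\theta$. Evaluating the current $b_*(f\,c_1(\Phi)\,\delta_Y)$ on invariant $(1,1)$-forms gives a hermitian matrix $u(c)$. Then $\langle c,c'\rangle$ is a positive constant times $\tr(u(c)u(c'))$.

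Let $v$ be finite. In the Raynaud uniformization of an abelian variety, a symmetric line bundle $L$ determines a symmetric bilinear form $\beta_L$ on the real cocharacter space of the torus, and a class $\tilde L$ on the reduction of the abelian quotient. We use Gubler's formula \cite{gu}, Theorem 6.7, in the polystable form of \cite{gu}, Remark 5.19 and \cite{gst}. On an alteration of a $d$-dimensional subvariety with a strictly polystable model, $c_1(L)^d$ is supported on the skeleton. On the open face $\sigma$ belonging to a stratum with closure $S$ of dimension $s$, it has density
\[ \frac{d!}{s!}\,\det(\beta_L|_\sigma)\,(\tilde L^s\cdot S) \]
with respect to the integral Lebesgue measure. This is polynomial in $L$, so ampleness is not required.

By polarization we may take $\Phi=L^{d-1}$ and $\Phi'=L'^{\,d'-1}$. Apply the formula to $L+L'+tP(b,b')$ on the product of strictly semistable alterations of $Y$ and $Y'$. On $\sigma\times\sigma'$ the determinant is
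\[ \det\beta\,\det\beta'-t^2\,\tr\big(\mathrm{adj}(\beta)\,\gamma\,\mathrm{adj}(\beta')\,\gamma^{\mathrm t}\big)+O(t^4)\,, \]
where $\beta,\beta'$ are the restrictions of $\beta_L,\beta_{L'}$, where $\gamma=\beta_\theta(b\,\cdot,b'\cdot)$, and where adj is the adjugate matrix. The degree on $S\times S'$ has no term linear in $t$, because $\tilde P$ has K\"unneth type $(1,1)$. Comparing coefficients of $t^2$ gives
\[ \langle c,c'\rangle=2\,\beta_\theta^{\otimes2}\big(u(c),u(c')\big)-\deg\big((w(c)\times w(c'))\cap\tilde P^2\big)\,. \]
Here, up to a common factor $(d-1)!$ divided by the degree of the alteration,
\[ u(c)=\sum_\sigma\frac{\tilde L^s\cdot S}{s!}\Big(\int_\sigma f\Big)\,b_*\mathrm{adj}(\beta)\,,\qquad w(c)=\sum_\sigma\frac{\det\beta}{(s-1)!}\Big(\int_\sigma f\Big)\,b_*(S\cap\tilde L^{s-1})\,, \]
the first sum being over $\dim\sigma>0$ and the second over $s>0$. The first term of $\langle c,c'\rangle$ is positive semi-definite because $\beta_\theta$ is positive definite. The second is the trace form on the Rosati-symmetric endomorphisms attached to the $1$-cycles $w(c),w(c')$, so it is positive semi-definite too.
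\end{proof}

\section{Components of the height of the Gross-Schoen cycle} \label{components}

Fix an embedding $\bar k\subset\CC$ and put $H=H_1(J,\rr)$, so that $H_i(J,\rr)=\wedge^iH$. On $\wedge^2H$ we have the non-degenerate symmetric form $q(\gamma,\gamma')=-\int_{\gamma\times\gamma'}P^2$. It is a multiple of the form induced by the intersection pairing of $X$, and $q([X],\gamma)=2\int_\gamma\theta$.

We use two facts on abelian varieties in characteristic zero. Homological and numerical equivalence agree, and the K\"unneth projectors and inverse Lefschetz operators are algebraic \cite{li}. Further, every algebraic class has a unique \emph{symmetrically distinguished} lift to the Chow group. These lifts include the symmetric divisors, and they are preserved by products and by push-forward and pull-back along homomorphisms \cite{os}. We call them distinguished for short.

Let $E$ be a $q$-self-adjoint endomorphism of $\wedge^2H$ induced by an algebraic correspondence. Let $Z_E\in\CH_2(J\times J)$ be the distinguished cycle whose class in $\wedge^2H\otimes\wedge^2H$ corresponds to $E$ under $q$. We use coordinates $(a,b)$ on $Z_E$. By definition we have, in the cohomology of $J\times J$,
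\begin{equation} \label{uE}
u_E:=\int_{Z_E}P(a,x)^2P(b,y)^2=-(E^*\otimes1)\,P(x,y)^2\,.
\end{equation}
Also
\begin{equation} \label{square}
Z_{E^2}=-(a,a')_*\big((Z_E\times Z_E)\cap P(b,b')^2\big)\,,
\end{equation}
since both sides are distinguished and have the same homology class. We define
\[ h(E)=(Z_E\times X\times X)\cdot P(a,x)^2P(b,y)^2P(x,y)\,. \]
Let $\nu_{E,v}$ be the push-forward to $(X\times X)_v^{\mathrm{an}}$ of the measure $c_1(P(a,x))^2c_1(P(b,y))^2$ on $Z_E\times X\times X$. The integral of a smooth or model function $F$ against $\nu_{E,v}$ is an intersection number with the trivial bundle metrized by $F$. So Lemma \ref{weight}, in weight $6$ with $Y'=X\times X$, applies to both $h(E)$ and $\nu_{E,v}$. In particular they are well defined and linear in $E$.

Give $\xi$ and $\oo(\Delta)$ their admissible metrics, where $\Delta$ is the diagonal of $X\times X$. Let $G_v=-\log\|1\|_v$ be the Green's function of $\Delta$. By \cite{zh}, Sections 2 and 3 we have on $X\times X$
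\begin{equation} \label{poincare}
P(x,y)=\xi(x)+\xi(y)-\oo(\Delta)+\mathrm{constant}\,,\qquad\varphi(X_v)=-\int G_v\,c_1(P(x,y))^2\,.
\end{equation}
Put $Q_v(E)=\int G_v\,d\nu_{E,v}$.

\begin{prop} \label{local}
If $E$ is diagonalizable with non-negative eigenvalues then $Q_v(E)\geq0$. Moreover $Q_v(1)\leq\varphi(X_v)$.
\end{prop}
\begin{proof}
For our purposes $G_v$ is a sum of kernels $f(x)f(y)$ with $f$ real and continuous. At an archimedean place this is the spectral expansion, which converges in $L^2$, and the measures are smooth. At a finite place the proof of Lemma \ref{weight} shows that the measures are dominated by a multiple of $c_1(\theta(x))c_1(\theta(y))$. Hence they are supported on the square of the reduction graph. There $G_v$ is the Green's function of the graph, a continuous positive semi-definite kernel, and Mercer's theorem applies.

Fix such an $f$. Let $c=(X,f,1,\mathrm{id})$, and for $F$ of the same kind as $E$ let
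\[ Fc=-(Z_F\times X,\ f(x),\ P(a,x)^2,\ b)\,. \]
By definition $\langle Fc,c\rangle=\int f(x)f(y)\,d\nu_{F,v}$. By (\ref{square}) and Lemma \ref{weight} we have $\langle Fc,Fc\rangle=\int f(x)f(y)\,d\nu_{F^2,v}$. For the first assertion take for $F$ a real polynomial in $E$ with $F^2=E$, and use Lemma \ref{positive}. For the second take $F=1$. Then
\[ 0\leq\langle c-Fc,c-Fc\rangle=\langle c,c\rangle-\int f(x)f(y)\,d\nu_{1,v}\,. \]
Summing over $f$ and using (\ref{poincare}) gives the claim.
\end{proof}

\begin{prop} \label{global}
Suppose that $E[X]=0$ and that $u_E$ restricts to zero on the diagonal of $J\times J$. Then $h(E)=-\sum_vQ_v(E)\log Nv$.
\end{prop}
\begin{proof}
Substitute (\ref{poincare}) for $P(x,y)$ in the definition of $h(E)$. The constant contributes a multiple of $q(E[X],[X])=0$.

For the term $\xi(x)$ apply Lemma \ref{weight} to $\Phi=P(a,x)^2\xi(x)$, which has weight $4$ on $Y'=X$. The term depends only on
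\[ a_*\big((Z_E\times X)\cap P(b,y)^2\big)=-2\,a_*(Z_E\cap\theta(b))\,. \]
This cycle is distinguished and has class $-E[X]=0$, so it vanishes. The same holds for the term $\xi(y)$.

By (\ref{induction}) the remaining term is $-(Z_E\times X)\cdot P(a,x)^2P(b,x)^2-\sum_vQ_v(E)\log Nv$. The first summand is a multiple of the coefficient of $m^2n^2$ in
\[ \big((ma+nb)_*Z_E\times X\big)\cdot P^4\,,\qquad m,n\in\zz\,. \]
The cycle $(ma+nb)_*Z_E$ is distinguished. The Fourier transform of its homology class is a multiple of the restriction of $u_E$ to the diagonal. So the cycle is zero in $\CH_2(J)$, and Lemma \ref{weight} in weight $4$ finishes the proof.
\end{proof}

\begin{prop} \label{projector}
Let $\Pi$ be the $q$-orthogonal projector onto $[X]$. Then $u_\Pi=\frac2g\theta(x)\theta(y)$ and $h(\Pi)=0$.
\end{prop}
\begin{proof}
We have $Z_\Pi=X_0\times X_0/2g$ with $X_0=\theta^{g-1}/(g-1)!$, which gives $u_\Pi$. By Lemma \ref{weight} for $\Phi=P(b,y)^2P(x,y)$ we may replace $(X_0\times X)\cap P(a,x)^2$ by its push-forward to $X$, which is $-2\theta|_X=-2g\xi$. The number $(X_0\times X)\cdot P(b,y)^2P(x,y)$ is additive in the point $x$ of $J$, and the points of the divisor $\xi$ add up to zero in $J$.
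\end{proof}

Now assume that $X_{\bar k}$ is exceptional. Then $z=X-[-1]_*X$ equals $\Gamma_*D$, for a smooth projective connected curve $C$, a rational divisor $D$ of degree zero on $C$, and a correspondence $\Gamma\in\CH_2(C\times J)_\qq$. Put
\[ M=\Gamma_*H_1(C,\rr)\subset\wedge^3H\,. \]
Let $E^{(3)}=\frac13(E_{12}+E_{13}+E_{23})$ be the endomorphism of $\wedge^3H$ obtained by averaging the action of $E$ on pairs of factors.

\begin{prop} \label{trivial}
If $E^{(3)}$ acts on $M$ as a scalar $\lambda$, then $h(E)=\lambda\,(\Delta_\xi,\Delta_\xi)$.
\end{prop}
\begin{proof}
Since $3P(a,x)^2P(y,x)$ is the coefficient of $m^2n$ in $P(ma+ny,x)^3$, there is a linear combination $w$ of the correspondences
\[ c\mapsto(ma+ny)_*\big((Z_E\times c)\cap P(b,y)^2\big) \]
such that for every $1$-cycle $c$ on $J$
\begin{equation} \label{w}
B(X,wc)=(Z_E\times X\times c)\cdot P(a,x)^2P(b,y)^2P(x,y)\,.
\end{equation}
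Here we have used Lemma \ref{weight} in weight $3$. The same computation in homology shows that $\int_{\gamma'\times w\gamma}P^3=-\int_{\gamma'\times\gamma}u_E\,P$ for $\gamma,\gamma'\in\wedge^3H$. By (\ref{uE}) this means that $w$ acts on $\wedge^3H$ as $E^{(3)}$.

Both (\ref{w}) and $B(X,c)$ change sign when $c$ is replaced by $[-1]_*c$. Hence
\[ 2h(E)-2\lambda B(X,X)=B(X,\Gamma'_*D)\,,\qquad\Gamma'=(w-\lambda)\circ\Gamma\,, \]
and $\Gamma'$ is zero on $H_1(C,\rr)$.

By the Deligne pairing, the function $t\mapsto B(X,\Gamma'_*t)$ on $C(\bar k)$, normalized by the degree, is a Weil height for the class $\Gamma'^*u$. Here $u\in\CH^2(J)$ is the push-forward of $-(X\times J)\cap P^3$, and it is homologically trivial. Write $\Gamma'=\sum r_i\Gamma_i$ with integral cycles $\Gamma_i$ and real numbers $r_i$ linearly independent over $\qq$. Each $\Gamma_i^*\colon H^3(J)\to H^1(C)$ is zero, hence so is the induced map of intermediate jacobians. Thus $\Gamma'^*u=0$ in $\mathrm{Pic}(C)_\rr$, and our function is bounded. So $D\mapsto B(X,\Gamma'_*D)$ is a bounded homomorphism on $\mathrm{Jac}(C)(\bar k)$. It is therefore zero.
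\end{proof}

\section{Proof of Theorem \ref{thmB}} \label{proofB}

Let $G\subset\Sp(H)$ be the algebraic group fixing all algebraic classes on all powers of $J$. By \cite{li} and \cite{ja}, the homological motives generated by $J$ form a semisimple Tannakian category. Hence $G$ is reductive, and its invariant tensors are exactly the real linear combinations of algebraic classes. The subspace $M$ is the image of the composite of $\Gamma$ with its adjoint, so it is $G$-stable.

Let $I$ be the complex structure on $H$. Then $I\in G(\rr)$, and conjugation by $I$ is a Cartan involution. So the elements of $G(\CC)$ that are unitary for the Hodge metric form a compact Zariski dense subgroup $G_c$, stable under complex conjugation. Using the Haar probability measure, put
\[ \Omega=\int_{G_c}\wedge^2(uIu^{-1})\,du\,. \]
This is a real endomorphism of $\wedge^2H$ that commutes with $G$. It is therefore algebraic.

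\begin{prop} \label{omega}
(a) The operator $\Omega$ is $q$-self-adjoint, fixes $[X]$, and is diagonalizable with eigenvalues in $[-1,1]$.\\
(b) The class $u_\Omega$ restricts to zero on the diagonal.\\
(c) The operator $\Omega^{(3)}$ acts on $M$ as $1/3$.
\end{prop}
\begin{proof}
Let $I'=uIu^{-1}$. It is symplectic and unitary, and $I'^2=-1$. So $\wedge^2I'$ is an involution that fixes $[X]$ and preserves both $q$ and the Hodge metric. Averaging gives \emph{(a)}.

We have $(\wedge^2I'^*\otimes1)P^2=((I'^*\otimes1)P)^2$. The class $(I'^*\otimes1)P$ corresponds to a symmetric bilinear form on $H_\CC$, so it restricts to zero on the diagonal. This gives \emph{(b)}.

The Hodge structure $M$ has types $(-2,-1)$ and $(-1,-2)$. So the derivation $I_1+I_2+I_3$ of $\wedge^3H$ has square $-1$ on $M$. As $M$ is $G$-stable, the same holds for $I'$. Thus $-3+2\sum_{i<j}I'_iI'_j=-1$ on $M_\CC$, which gives \emph{(c)}.
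\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $c=1/(2g+1)$ and $E=\Omega-c-(1-c)\Pi$. Then $E[X]=0$. On the diagonal $u_1$ restricts to $-4\theta^2$ and $u_\Pi$ restricts to $\frac2g\theta^2$. By the choice of $c$ and Proposition \ref{omega}(b), the class $u_E$ restricts to zero. So Proposition \ref{global} applies to $E$. Combining it with Propositions \ref{projector}, \ref{trivial} and \ref{omega}(c) we obtain
\[ \Big(\frac13-c\Big)(\Delta_\xi,\Delta_\xi)=h(E)=-\sum_vQ_v(E)\log Nv\,. \]
The operator $E+1+c$ is diagonalizable with non-negative eigenvalues. So Proposition \ref{local} gives $-Q_v(E)\leq(1+c)\varphi(X_v)$ at every place. It follows that
\[ (\Delta_\xi,\Delta_\xi)\leq\frac{3(g+1)}{g-1}\,\varphi(X)\,. \]
By (\ref{zhang}) this is equivalent to $(\omega,\omega)_a\leq4\varphi(X)$.
\end{proof}

\section{Effective divisors and reduction graphs} \label{divisors}

In this section $C$ denotes various absolute constants, $g$ is large and $n=2g-2$. The dual graph of a stable curve carries the canonical divisor $K(p)=2g_p-2+\mathrm{val}(p)$. We view $K$ as a measure of mass $n$ on the vertices. Note that $K(p)\geq1$ and $\mathrm{val}(p)\leq3K(p)$.

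A \emph{bond} is the set of edges joining two complementary connected sets of vertices. Its \emph{size} is the smaller of their two masses. The function
\[ \rho(i)=\frac{i}{16\pi}\log\frac{\mathrm{e}\,n}{i} \]
is increasing and subadditive on $(0,n]$. We call a family $a=(a_e)$ of non-negative reals on the edges \emph{expanding} if $\sum_e\sqrt{a_e}\geq\rho(i)$ for every bond, where the sum is over the edges of the bond and $i$ is its size. Let $\kappa=12\lambda-\delta$ be the usual ample class on $\mbar_g$.

\begin{prop} \label{section}
For large $g$ and all large $m$, the bundle $m\kappa$ has a non-zero section with the following property. At every stable curve, its expansion in the smoothing parameters $t_e$ of the nodes involves only monomials $\prod t_e^{ma_e}$ with $a$ expanding.
\end{prop}
\begin{proof}
Bonds with $b$ edges and of size $i$ correspond to the gluing map $\mbar_{h,b}\times\mbar_{h',b}\to\mbar_g$, where $2h-2+b=i$ and $2h'-2+b=n-i$. Its conormal bundle is the direct sum of the line bundles $\psi_e+\psi_e'$. Filter the formal neighbourhood by monomial ideals. Then the required vanishing along this map imposes at most
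\[ \sum_a h^0\Big(\mbar_{h,b}\times\mbar_{h',b}\,,\ m\kappa+\sum_ema_e(\psi_e+\psi'_e)\Big) \]
linear conditions, the sum being over $a\in(\frac1m\zz_{\geq0})^b$ with $\sum\sqrt{a_e}<\rho(i)$. All these bundles are ample.

By \cite{mi07}, the Weil-Petersson volume $V_{h,b}(L)$ is the integral of $\exp(2\pi^2\kappa+\frac12\sum L_e^2\psi_e)$. Put $L_e=2\pi\sqrt{a_e}$, divide by $h^0(\mbar_g,m\kappa)$ and let $m$ tend to infinity. By Riemann-Roch the limit is at most
\begin{equation} \label{loss}
\frac{C}{V_g}\int_{\sum L_e<2\pi\rho(i)}V_{h,b}(L)\,V_{h',b}(L)\prod_eL_e\,dL_e\,.
\end{equation}

We recall from \cite{mi}, Section 3 that $V_{h,b}(L)\leq\mathrm{e}^{\sum L_e/2}V_{h,b}$, and that $V_{h,b}\leq V_{h+1,b-2}$ for $b\geq4$. For $b\leq3$ the volume $V_{h,b}$ has order of magnitude $(i-1)!\,(4\pi^2)^i/\sqrt i$ by \cite{mz}. These facts give $V_{h,b}V_{h',b}\leq CV_g/\binom ni$.

Put $T=2\pi\rho(i)$. Then (\ref{loss}) is at most $C\mathrm{e}^{T}\,T^{2b}/\big((2b)!\binom ni\big)$. Now $\mathrm{e}^{2T}=(\mathrm{e}n/i)^{i/4}\leq(n/i)^{2i/3}$ and $\binom ni\geq(n/i)^i$. So the sum of (\ref{loss}) over all $b$ and all $i\leq n/2$ is at most $C\sum_{i\leq n/2}(i/n)^{i/3}$. This tends to zero with $1/g$. Hence for large $g$ there are fewer conditions than sections.
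\end{proof}

Give the edges lengths $\ell_e>0$. Let $r(p,q)$ be the effective resistance, and put
\[ R=\sum_{p,q}K(p)K(q)\,r(p,q)\,. \]

\begin{prop} \label{graph}
If $a$ is expanding, then $R/g\leq CA/\log g$, where $A=\sum_ea_e\ell_e$.
\end{prop}
\begin{proof}
We first show that every set $S$ of vertices with $K(S)\leq n/2$ satisfies $\sum_{e\in\partial S}\sqrt{a_e}\geq\rho(K(S))$. By subadditivity we may assume $S$ connected. Then $\partial S$ is a disjoint union of bonds, one for each component of the complement. If one of these components has mass at least $n/2$, its bond has size at least $K(S)$. Otherwise the sizes add up to $n-K(S)\geq K(S)$. Both cases give the claim.

Take norms with respect to $K$, and put $\ee(f)=\sum_ea_e(\nabla_ef)^2$ and $N=n^{2/3}$. Integrating the claim over the level sets of $f$ gives
\begin{equation} \label{l1}
\|f-\mathrm{median}(f)\|_1\leq16\pi\sum_e\sqrt{a_e}\,|\nabla_ef|\,.
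\end{equation}
Next let $f\geq0$ be supported on a set of mass at most $N$. Integrating over the level sets of $f^2$ gives
\[ \frac{\log n}{48\pi}\,\|f\|_2^2\leq\sum_e\sqrt{a_e}\,|\nabla_e(f^2)|\leq\sqrt{6\,\ee(f)}\,\|f\|_2\,. \]
So $\ee(f)\geq\Lambda\|f\|_2^2$ for such $f$, with $\Lambda=(\log n)^2/C$.

Let $H_t$ be the heat semigroup of $\ee$ on $L^2(K)$, with kernel $p_t$. Fix $x$, write $p=p_t(x,\cdot)$, and put $u(t)=\|p\|_2^2$. Then $u(0)\leq1$. The function $(p-1/N)_+$ is supported on a set of mass at most $N$, so
\[ u'=-2\ee(p)\leq-2\Lambda\|(p-1/N)_+\|_2^2\leq-2\Lambda(u-2/N)\,. \]
Put $t_0=(\log N)/\Lambda\leq C/\log g$. Then $u(t_0/2)\leq3/N$ for every $x$, and hence $p_{t_0}\leq3/N$ everywhere.

Let $(f_j)$ be a basis of the functions of mean zero that is orthonormal for $\sum_e(\nabla_ef)^2/\ell_e$. Then $r(p,q)=\sum_j(f_j(p)-f_j(q))^2$, so $R=2n\sum_j\|f_j\|_2^2$. The resistance between the ends of $e$ is at most $\ell_e$. Therefore
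\[ \sum_j\|f_j-H_{t_0}f_j\|_2^2\leq t_0\sum_j\ee(f_j)\leq t_0A\,. \]
Let $f$ be a unit vector in the span of the $f_j$. By (\ref{l1}) and Cauchy-Schwarz,
\[ |H_{t_0}f(x)|\leq\frac3N\,\|f-\mathrm{median}(f)\|_1\leq\frac{C\sqrt A}{N}\,. \]
So $\sum_jH_{t_0}f_j(x)^2\leq CA/N^2$ for all $x$, and $\sum_j\|H_{t_0}f_j\|_2^2\leq CAn^{-1/3}$. The two estimates together prove the proposition.
\end{proof}

\section{Proof of Theorem \ref{thmC}} \label{proofC}

Let $S$ be a fine moduli space of curves of genus $g$ with level $3$ structure, with a compactification carrying a stable curve. We use the following results of X. Yuan \cite{yu}. There is an adelic line bundle $\langle\omega_a,\omega_a\rangle$ on $S$ whose height function is $(\omega,\omega)_a/[k:\qq]$. There is an adelic divisor $\Phi$, with underlying divisor zero, whose height function is $\varphi(X)/[k:\qq]$. The geometric part of $\langle\omega_a,\omega_a\rangle$ is $\kappa-E$ for another adelic divisor $E$. At a discrete valuation of the function field of $S$, the Green's functions of $E$ and $\Phi$ are Zhang's invariants $\varepsilon$ and $\varphi$ of the reduction graph. Effectivity of such geometric adelic divisors can be tested at discrete valuations.

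Let $\delta$ be the total length of a reduction graph and let $\tau\leq\delta/4$ be its tau constant. By \cite{ci} we have
\[ \varepsilon=\frac{4g-4}{g}\,\tau+\frac{R}{2g}\,,\qquad\varphi=\frac{5g-2}{g}\,\tau+\frac{R}{4g}-\frac\delta4\,. \]
Hence $\varepsilon+4\varphi\leq5\delta+2R/g$.

By \cite{bg} the slope of the effective cone of $\mbar_g$ tends to zero. So for large $g$ and suitable $m$ there is a non-zero section $s_1$ of $m\kappa$ that vanishes to order at least $20m$ along the boundary. Let $s_2$ be a section of $m\kappa$ as in Proposition \ref{section}.

At a discrete valuation the edge lengths are the valuations of the $t_e$. So $s_1$ has order at least $20m\delta$. By Proposition \ref{graph}, the order of $s_2$ is at least $8mR/g$ once $g$ is large. Thus the section $s_1s_2$ of $2m\kappa$ has order at least $4m(\varepsilon+4\varphi)$. This means that $\frac12\kappa-E-4\Phi$ is effective. As $\kappa$ is big, the geometric part of $\langle\omega_a,\omega_a\rangle-4\Phi$ is big.

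The height inequality of Yuan and Zhang \cite{yz}, Theorem 5.3.5 now gives constants $c_1,c_2>0$ and a dense open subset of $S$ on which
\[ \frac{(\omega,\omega)_a-4\varphi(X)}{[k:\qq]}\geq c_1h_F(X)-c_2\,, \]
where $h_F$ is the stable Faltings height. For an exceptional curve the left hand side is at most zero, by Theorem \ref{thmB}. This proves Theorem \ref{thmC}. \qed

\section{Galois invariant torsion classes} \label{torsion}

\begin{prop} \label{order}
Let $A$ be an abelian variety of dimension $n\geq2$ over a number field $k$, with $\End(A_{\bar k})=\zz$ and with Tate module $T=\prod_\ell T_\ell$. Every Galois invariant element of $(\wedge^3T)(-1)\otimes\qq/\zz$ has order at most $C\max([k:\qq],h_F(A))^C$, where $C$ depends only on $n$.
\end{prop}
\begin{proof}
Consider the group of pairs $(\gamma,\chi)\in\mathrm{GL}_{2n}\times\mathbb{G}_m$ with $\det\gamma=\chi^n$. It acts on the third exterior power by $\chi^{-1}\wedge^3\gamma$. The Galois group acts through it, with $\chi$ the cyclotomic character.

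Let $\tau\neq0$ be a vector over $\qbar$ whose stabilizer acts irreducibly on $\qbar^{\,2n}$. Then the stabilizer is reductive. Suppose that $\chi$ is non-trivial on its identity component. Then $\chi$ is non-trivial on a cocharacter of the connected centre of that component. Summing over conjugates, we may take the cocharacter central in the whole stabilizer. By Schur's lemma it is $t\mapsto(t^j,t^{2j})$ with $j\neq0$. But this multiplies $\tau$ by $t^j$, a contradiction. The number of components of the stabilizer is bounded, so $\chi^c=1$ on it for some $c$ depending only on $n$.

Put $r=4n^2$. Consider the equations $\det\gamma_i=\chi_i^n$ and $(\wedge^3\gamma_i)\tau=\chi_i\tau$ for $0\leq i\leq r$. Let $\Psi$ be the determinant of $\gamma_1,\ldots,\gamma_r$, viewed as vectors in $r$-space. We have shown that $\tau_j\,\Psi\,(\chi_0^c-1)\prod_i\chi_i$ vanishes on the common zeros of these equations, for every coordinate $\tau_j$. By the Nullstellensatz there are positive integers $b,m$, depending only on $n$, such that $b$ times the $m$-th power of each of these polynomials lies in the ideal of the equations over $\zz$.

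Let $\Lambda_\ell\subset\End(T_\ell)$ be the $\zz_\ell$-span of the Galois image. By Faltings's theorem it has finite index $i_\ell$. Let $w$ be the largest integer such that $\chi^c\equiv1\pmod w$ on the Galois group. An invariant element of order $\ell^v$ lifts to a primitive vector $\tau$ that satisfies the equations modulo $\ell^v$. Take for $\gamma_1,\ldots,\gamma_r$ Galois elements that form a basis of $\Lambda_\ell$, and let $\gamma_0$ vary. We find that $\ell^v$ divides $b(i_\ell w)^m$.

The Galois image in $(\zz/w)^\times$ is killed by $c$ and has index at most $[k:\qq]$. Hence $w\leq C[k:\qq]^2$. It remains to bound $\prod i_\ell$ over any finite set of primes. The corresponding $\Lambda_\ell$ define a Galois stable lattice $\Lambda$ in $\End(T)\cong T^{2n}$, which is the Tate module of an abelian variety $A'$ isogenous to $A^{2n}$ over $k$. By the isogeny theorem \cite{mw}, \cite{gr}, there is an isogeny $A^{2n}\to A'$ of degree $d\leq C\max([k:\qq],h_F(A))^C$. Since $\End(A)=\zz$, the image of its Tate module is a left ideal $\End(T)u$, of index $d$ in $\Lambda$. As $1\in\Lambda$, this ideal contains $d$. So $d\,\End(T)\subset\Lambda$, and $\prod i_\ell\leq d^r$.
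\end{proof}

\section{Proof of Theorem \ref{thmA}} \label{proofA}

Fix a large $g$ and put $d=3g-3$. From now on constants may depend on $g$. Let $S$ be a component of the moduli space with level $3$ structure, defined over $k_0=\qq(\zeta_3)$. Let $\Sigma\subset S(\qbar)$ be the set of exceptional curves above the open set of Theorem \ref{thmC}. It is Galois stable and has bounded Faltings height. Algebraic triviality is preserved by specialization, so it suffices to prove that $\Sigma$ is not Zariski dense.

Let $H$ now denote integral first homology, and put $V=(\wedge^3H/H)(-1)$. The Ceresa cycle defines an admissible normal function $\nu$ on $S$ with values in the intermediate jacobian of $V$. Its algebraic monodromy group is $V_\qq\rtimes\Sp_{2g}$ \cite{htor}. The associated period domain $\dd$ is open in the variety $\check\dd$ of pairs $(F,v)$, where $F$ is a Lagrangian filtration of $H_\CC$ and $v\in V_\CC/F^0$. On $\dd$ we represent $v$ by a vector in $V_\rr$. Choose a fundamental set $\mathcal F\subset\dd$ on which this vector is bounded and $F$ lies in finitely many translates of the Siegel fundamental domain. The set $\mathcal G$ of pairs $(s,x)\in S(\CC)\times\mathcal F$ such that $x$ is a period point of $s$ is definable in $\rr_{\mathrm{an},\exp}$ \cite{bbkt}.

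Put $W=\End(H)\oplus\End(V)$. Consider parameters $p=(t_1,\ldots,t_N,\pi,b)$ with $N=\mathrm{rank}\,W$, $t_i\in W_\CC$, $\pi\in\End(V_\CC)$ and $b\in V_\CC$. The conditions
\[ t_i\in F^0\,,\qquad\pi\in F^0\,,\qquad\pi(v)\equiv b\pmod{F^0} \]
define a closed subset of $\check\dd$. Let $Y_p$ be the union of its irreducible components of codimension greater than $d$. The $Y_p$ form a constructible family.

\begin{prop} \label{complexity}
Let $s\in\Sigma$ have degree $D$ over $k_0$, and let $(s,x)\in\mathcal G$. Then $x\in Y_p$ for a rational parameter $p$ of multiplicative height at most $CD^C$.
\end{prop}
\begin{proof}
By \cite{bbdu}, Theorem 4.1, the lattice of Hodge classes in a fixed tensor construction on a principally polarized abelian variety $J$ over $k$ has discriminant at most $C\max([k:\qq],h_F(J))^C$. So the Hodge classes in $W$ at $x$ have a basis $(t_i)$ with Hodge norms at most $CD^C$. By the matrix lemma \cite{mwp} the reduced period matrix has entries $O(D)$. Hence the coordinates of the $t_i$ are at most $CD^C$.

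Let $Z$ be the special subvariety through $J=J_s$ on which the $t_i$ remain Hodge. If $Z$ has codimension greater than $d$ in $\mathcal A_g$, take $p=(t_i,0,0)$, padded with zeros.

Assume that the codimension is at most $d$. If all simple factors of $J$ had dimension at most $g-4$, the codimension would be at least $4(g-4)>d$. So $J$ has a simple abelian subvariety $A$ of dimension $n\geq g-3$. Let $V_A\subset V_\qq$ be the primitive part of $\wedge^3H_1(A,\qq)(-1)$. We claim that $\End(A)=\zz$ and that the Hodge structure $V_A$ is irreducible. If not, the factor $A$ would move along $Z$ in a proper special subvariety with simple generic member. By Satake's classification \cite{sa} such a subvariety has dimension at most $n^2/4+n$. Then $\dim Z\leq g^2/4+g+6$, which is impossible for large $g$.

Let $\pi$ be the orthogonal projector of $V_\qq$ onto $V_A$. It is a polynomial expression in the central idempotent of $\End(J)_\qq$ that belongs to $A$. That idempotent has height polynomial in the heights of the $t_i$, and it is defined over $k=k_0(s)$ because of the level structure. So $\pi$ has height at most $CD^C$, and $h_F(A)=O(\log2D)$. Moreover there is an integer $0<m\leq CD^C$ such that $\varpi=m\pi$ maps $V$ to $\wedge^3H_1(A,\zz)(-1)$. The map $\varpi$ is Galois equivariant on \'etale homology.

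Since $V_A$ is irreducible of level three, $\varpi$ kills the Abel-Jacobi image of every algebraically trivial cycle. The algebraically trivial cycles form a divisible group. So the Ceresa cycle of $X_s$ is algebraically equivalent to a cycle $z_0$ that is torsion in $\CH_1(J_{\bar k})$, and $\varpi\nu(s)=\varpi\,\mathrm{AJ}(z_0)$. On torsion cycles the Abel-Jacobi map agrees with Bloch's Galois equivariant map to \'etale homology with coefficients in $\qq/\zz$ \cite{bl}. For $\sigma\in\mathrm{Gal}(\bar k/k)$ the cycle $\sigma z_0-z_0$ is algebraically trivial. Hence $\varpi\nu(s)$ is a Galois invariant torsion class. By Proposition \ref{order} its order is at most $CD^C$.

Write $x=(F,v)$ with $v\in V_\rr$. We have shown that $b=\pi(v)$ is rational, of height at most $CD^C$. Take $p=(0,\pi,b)$. The conditions then have codimension at least $\frac12\dim V_A>d$ at $x$.
\end{proof}

For an irreducible subvariety $T$ of $S_\CC$, let $\dd_T\subset\dd$ be the orbit of a period point of $T$ under the connected algebraic monodromy group of $T$. Call $T$ \emph{atypical} if $\mathrm{codim}_\dd\,\dd_T>\mathrm{codim}_S\,T$.

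\begin{prop} \label{atypical}
The atypical subvarieties of positive dimension are contained in a proper closed subset $S'$ of $S_\CC$.
\end{prop}
\begin{proof}
We use the theorem of Baldi and Urbanik \cite{bu}, Theorem 7.1, recalled in \cite{kt}, Section 2. It gives finitely many Hodge subdata $(G_i,\dd_i)$ with normal subgroups $N_i\subset G_i$, such that for every maximal atypical $T$ the domain $\dd_T$ is, up to monodromy, an $N_i$-orbit in some $\dd_i$. If $\dd_i\neq\dd$, then $T$ lies in the preimage of $\dd_i$, which is a proper closed algebraic subset.

If $\dd_i=\dd$, then $N_i$ is normalized by $V_\qq\rtimes\Sp_{2g}$. When $\dim T>0$, Torelli's theorem shows that $N_i$ surjects onto $\Sp_{2g}$. As $V_\qq$ is irreducible and non-trivial, $N_i$ then contains $V_\qq\rtimes\Sp_{2g}$. So $\dd_T=\dd$, and $T$ is not atypical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $s\in\Sigma$ have large degree $D$. We apply the counting theorem of Habegger and Pila \cite{hp}, Corollary 7.2 to the definable set of triples $(p,s',x)$ with $p$ real, $(s',x)\in\mathcal G$ and $x\in Y_p$. By Proposition \ref{complexity} the $D$ conjugates of $s$ give triples with distinct $s'$ and with $p$ rational of height at most $CD^C$. Hence this set contains a continuous path $(p(t),s(t),x(t))$, $t\in[0,1]$, analytic on $(0,1)$, with the following properties: $p(t)$ is semi-algebraic, $s(t)$ is not constant, and $s(0)$ is a conjugate of $s$.

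The $p(t)$ lie on a complex algebraic set of dimension at most one. So the $x(t)$ lie in an algebraic subset $Y\subset\check\dd$ of codimension at least $d$. Let $T$ be the Zariski closure of the $s(t)$. It is irreducible, has positive dimension, and contains $s(0)$.

The graph of the period map of $T$ meets $T\times(Y\cap\dd_T)$ in a component of dimension at least one whose projection to $T$ is Zariski dense. The Ax-Schanuel theorem for mixed Hodge structures \cite{ch}, \cite{gk} says that such a component has the expected dimension. Thus
\[ 1\leq\dim T+\dim Y-\dim\dd_T\leq\mathrm{codim}_\dd\,\dd_T-\mathrm{codim}_S\,T\,. \]
So $T$ is atypical, and $s(0)\in S'$ by Proposition \ref{atypical}.

The Zariski closure of $S'\cap S(\qbar)$ is a proper subset of $S$ defined over a number field. The union of its conjugates contains all points of $\Sigma$ of large degree. The other points of $\Sigma$ have bounded height and bounded degree, so they are finite in number. Hence $\Sigma$ is not Zariski dense.
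\end{proof}

\end{document}
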